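# The Cartan decomposition of a spherical homogeneous space: a proof of Batyrev's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G/H$ be a complex spherical homogeneous space and $K\subset G$ a maximal compact subgroup. We prove Batyrev's conjecture: $K\backslash G/H$ is homeomorphic to the valuation cone $\mathcal V$, and the stabilizers along each open face are maximal compact subgroups of the corresponding satellite of $H$. We deduce that spherical amoebas converge to spherical tropicalizations, with a rate. We also prove the existence half of the Cartan decomposition $G/H=K\exp(\mathcal V)x_0$ conjectured by Kaveh and Manon, and show that its uniqueness half is false.

## 1. Introduction

Let $G$ be a connected complex reductive group, $K$ a maximal compact subgroup and $B$ a Borel subgroup. Let $O=G/H$ be spherical, meaning that $B$ has an open orbit in it. Let $\Lambda$ be the lattice of weights $\chi$ of $B$-eigenfunctions $f_\chi\in\mathbb C(O)$, and put $N_{\mathbb R}=\operatorname{Hom}(\Lambda,\mathbb R)$. The $G$-invariant valuations form the *valuation cone*
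$$\mathcal V=\{v\in N_{\mathbb R}:\langle\sigma,v\rangle\le 0\text{ for every spherical root }\sigma\}.$$
The spherical roots are linearly independent, so $\mathcal V$ is a manifold with corners.

Over non-Archimedean fields, $\mathcal V$ governs the Cartan decomposition. Luna and Vust [LV] identified its lattice points with the $G(\mathbb C[[u]])$-orbits in $O(\mathbb C((u)))$. Tevelev and Vogiannou [TV] tropicalize a Puiseux series point $\gamma$ of $O$ by
$$\langle\chi,\operatorname{trop}\gamma\rangle=\operatorname{ord}_u\,(gf_\chi)(\gamma),\qquad g\in G\text{ general}.$$
For a subvariety $Y$, the closure of the image of its Puiseux points is $\operatorname{Trop}Y\subset\mathcal V$. For every embedding $X$ of $O$, Coles [C] extended this map to a retraction $X^{\rm an}\to\operatorname{Trop}_G(X)$ of the Berkovich space, defined by the compact analytic group $G^\beth$. This paper establishes the Archimedean counterpart, with $K$ in place of $G^\beth$.

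A primitive lattice point $v\in\mathcal V$ determines a smooth embedding $O\sqcup D_v$, where $D_v$ is an orbit of codimension one with valuation $v$. The group $G$ is transitive on the nonzero normal vectors to $D_v$. By [BM, Theorem 1.1], their stabilizer depends up to conjugacy only on the face $F$ of $\mathcal V$ whose relative interior $F^\circ$ contains $v$. It is the *satellite* $H_F$. The satellite of the smallest face is $H$.

**Conjecture (Batyrev; [BHHK, Conjecture 6]).** The space $K\backslash G/H$ is a stratified manifold with corners, homeomorphic to $\mathcal V$ as a stratified space. The stabilizers of points in the stratum corresponding to $F^\circ$ are maximal compact subgroups of $H_F$.

### Previous results

For symmetric spaces this is the classical polar decomposition [FJ], and for horospherical spaces it follows from the Iwasawa decomposition. The best general results known to me are these.

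- Brion [Br] identified the $K$-orbit space of a projective spherical variety with its moment polytope. The facets meeting the image of $O$ come from colors, not from spherical roots.
- Knop, Krötz, Sayag and Schlichtkrull [KKSS] proved a polar decomposition with $K$ replaced by a larger compact set. Tanaka [Ta] proved a Cartan decomposition $G=KAH$ for reductive $H$. Both works cover real spherical spaces, and both give coverings rather than parametrizations of the orbit space.
- Batyrev, Harada, Hofscheier and Kaveh [BHHK] showed, for quasi-affine $O$, that Akhiezer's spherical functions separate $K$-orbits and that the limit of the resulting amoebas of $O$ contains $\mathcal V$. They asked when amoebas of subvarieties converge to tropicalizations, as they do in tori [J]. They conjectured this for horospherical $O$.
- Kaveh and Manon [KM, §7] related amoebas to tropicalizations assuming a conjectural Cartan decomposition.

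### New results

Fix any smooth projective toroidal embedding $X$ of $O$; such embeddings always exist. Let $D_1,\dots,D_m$ be its boundary divisors, $e_i\in\mathcal V$ their valuations, and $s_i$ the canonical section of $\mathcal O(D_i)$.

**Theorem A.** *There is a continuous $K$-invariant map $\operatorname{Log}:O\to\mathcal V$ with the following properties.*

1. *It induces a homeomorphism $K\backslash G/H\to\mathcal V$.*
2. *If $\operatorname{Log}x\in F^\circ$, then $K_x$ is a maximal compact subgroup of a conjugate of $H_F$.*
3. *For any continuous Hermitian metrics on the $\mathcal O(D_i)$, the function $\operatorname{Log}+\sum_i\log\|s_i\|\,e_i$ is bounded on $O$.*
4. *The homeomorphism in (1) extends to a homeomorphism $K\backslash X(\mathbb C)\to\operatorname{Trop}_G(X)$ that takes each $G$-orbit onto its tropicalization.*

Parts (1) and (2) prove Batyrev's conjecture. Since $\mathcal V=N_{\mathbb R}$ exactly when $O$ is horospherical [K1, Corollary 6.2], we also obtain [BHHK, Conjecture 7]: $K\backslash O$ is homeomorphic to a Euclidean space if and only if $O$ is horospherical.

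The map $\operatorname{Log}$ involves choices. The matching of strata with faces is nevertheless intrinsic: the closure in $X$ of the stratum of $F$ meets exactly the orbits whose cones lie in $F$. The corner structure is topological, and §7 shows that it cannot in general be the quotient smooth structure.

Write $d_{\rm H}$ for Hausdorff distance. Let $\mathcal Y\subset O\times\mathbb C^*$ be an irreducible closed subvariety dominating $\mathbb C^*$, with fibres $Y_u$. Let $\operatorname{Trop}\mathcal Y$ be the tropicalization of its generic fibre, viewed over Puiseux series in $u$.

**Theorem B.**

1. *For all sufficiently small $u\neq0$,*
$$d_{\rm H}\Big(\frac{\operatorname{Log}Y_u}{-\log|u|},\ \operatorname{Trop}\mathcal Y\Big)\le\frac{\rm const}{-\log|u|}.$$
*In particular $d_{\rm H}(\operatorname{Log}Y,\operatorname{Trop}Y)<\infty$ for every closed subvariety $Y\subset O$.*
2. *If $O$ is quasi-affine, the spherical amoebas $\operatorname{sLog}_{\Gamma,t}(Y)$ of [BHHK] converge to the image of $\operatorname{Trop}Y$ in $\mathbb R^\Gamma$ as $t\to0$, at Hausdorff distance $O(1/|\log t|)$.*

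Part (2) answers both convergence questions of [BHHK] with no further condition on $O$ or $Y$, and proves their Conjecture 3.

**Theorem C.** *Let $T$ be the complexification of the compact torus $K\cap B$. There is a point $x_0$ in the open $B$-orbit such that $T/T_{x_0}$ has character lattice $\Lambda$ and*
$$G/H=K\exp(\mathcal V)\,x_0 .$$
*For $\mathrm{SL}_2^3/\operatorname{diag}\mathrm{SL}_2$, no choice of $K$, of a maximal torus of $B$, and of $x_0$ in the open $B$-orbit makes $v\mapsto K\exp(v)x_0$ a bijection from $\mathcal V$ to $K\backslash G/H$.*

Here $\exp$ is taken in $T/T_{x_0}$. Thus the existence assertion of [KM, Assumption 7.1] always holds, while its uniqueness assertion can fail.

### Method

We pass to the real oriented blow-up of $X$. We show that each of its closed faces, modulo $K$, is a cone over its boundary, with stabilizers constant along rays. The space $\operatorname{Trop}_G(X)$ has the same recursive structure, so the homeomorphism can be built by induction.

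Section 3 is an algebraic form of Mostow's covariant fibration [Mo]. The use of curve selection in §4 follows an idea of Milnor [Mi] and Durfee [D]. The slice in §7 comes from Knop's proof of the local structure theorem [K2].

## 2. Toroidal embeddings

The complement of the open $B$-orbit in $O$ is a divisor, whose components are the *colors*. Let $\mathcal D$ be its closure in $X$. That $X$ is *toroidal* means that $\mathcal D$ contains no $G$-orbit. We use the following standard facts ([K1], [Ti, §29], [BB, §2]).

**(T1)** The divisor $X\setminus O=\bigcup D_i$ has simple normal crossings. Let $\Sigma$ be the set of $I\subset\{1,\dots,m\}$ with $\bigcap_{i\in I}D_i\ne\emptyset$, including $I=\emptyset$. For $I\in\Sigma$, the vectors $e_i$ with $i\in I$ are part of a lattice basis. The cones they generate, denoted $\operatorname{cone}(I)$, form a fan with support $\mathcal V$.

**(T2)** For $I\in\Sigma$, the set $O_I=\bigcap_{i\in I}D_i\setminus\bigcup_{j\notin I}D_j$ is a $G$-orbit, with normal bundle $\bigoplus_{i\in I}\mathcal O(D_i)|_{O_I}$. The group $G$ is transitive on the open subset $\mathcal N_I$ of this bundle where all components are nonzero.

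**(T3)** The divisor of $f_\chi$ is $\sum_i\langle\chi,e_i\rangle D_i$ plus a divisor supported on $\mathcal D$.

We linearize $\mathcal O(D_i)$ so that $s_i$ is invariant. Let $F(I)$ be the face of $\mathcal V$ whose relative interior contains that of $\operatorname{cone}(I)$.

**Lemma 2.1.** $\mathcal N_I\cong G/H_{F(I)}$.

*Proof.* This is clear for $I=\emptyset$. Otherwise blow up $\overline{O_I}$. By (T3), the exceptional divisor has valuation $v=\sum_{i\in I}e_i$, a primitive point of $F(I)^\circ$. Its open orbit is $\mathcal N_I/\mathbb C^*$. The nonzero normal vectors to that orbit form $\mathcal N_I$. ∎

The space $\operatorname{Trop}_G(X)$ is the canonical compactification of the fan [C]: each $\operatorname{cone}(I)=[0,\infty)^I$ is replaced by $[0,\infty]^I$. Applying $a\mapsto e^{-a}$ to each coordinate identifies it with the cubical complex
$$\square=\{\tau\in[0,1]^m:S(\tau)\in\Sigma\},\qquad S(\tau)=\{j:\tau_j<1\}.$$
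The tropicalization of $O_I$ is the locus where exactly the coordinates in $I$ vanish. The map
$$\square\cap(0,1]^m\longrightarrow\mathcal V,\qquad\tau\longmapsto-\sum_j(\log\tau_j)\,e_j\tag{1}$$
is a homeomorphism. It sends $\tau$ into the relative interior of $\operatorname{cone}(S(\tau))$.

## 3. An exhaustion with one critical orbit

Complex quasi-projective varieties are regarded as real semialgebraic sets. A *radial function* on a smooth semialgebraic $K$-manifold is a smooth, semialgebraic, proper, $K$-invariant function $f\ge0$ whose critical set is a single $K$-orbit. We call this orbit the *core*. It is necessarily the set where $f$ attains its minimum.

We use the Kempf–Ness theorem [KN] in the following form. Let a reductive group $L$ act linearly on a Hermitian space whose norm is invariant under a maximal compact subgroup $K_L$. On a closed $L$-orbit, the critical points of the squared norm form one $K_L$-orbit. The stabilizer in $L$ of such a point is the complexification of its stabilizer in $K_L$.

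**Lemma 3.1.** *For every algebraic subgroup $G'\subset G$, the space $G/G'$ has a radial function such that $K_c$ is maximal compact in $G_c$ for every $c$ in the core.*

*Proof.* Write $G'=R\ltimes U'$, with $R$ reductive and $U'$ unipotent. By the Borel–Tits theorem [Hu, §30.3], there is a parabolic subgroup $Q\supset G'$ whose unipotent radical $U$ contains $U'$. The complexification $L$ of $K_L=K\cap Q$ is a Levi subgroup of $Q$. After conjugating $G'$ in $Q$, we may assume $R\subset L$. Since $G=KQ$,
$$G/G'=K\times_{K_L}(Q/G'),\qquad Q/G'=L\times_R(U/U').$$

Let $\mathfrak u_j$ be the lower central series of $\mathfrak u$. Choose an $R$-stable complement $W_j$ to $(\mathfrak u'\cap\mathfrak u_j)+\mathfrak u_{j+1}$ in $\mathfrak u_j$, and put $W=\bigoplus W_j$. The map $(w_j)\mapsto\exp(w_1)\exp(w_2)\cdots U'$ is an $R$-equivariant isomorphism of varieties $W\to U/U'$. So $Q/G'$ is the vector bundle $L\times_RW$.

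Since $R$ is reductive, there is an $L$-module $E$ with a closed orbit $Le$ such that $L_e=R$. There is also an $L$-module $E'$ containing $W$ as an $R$-submodule. The map $[l,w]\mapsto(le,lw)$ embeds $L\times_RW$ as a subbundle of $Le\times E'$, hence as a closed subvariety of $E\oplus E'$. Choose $K_L$-invariant Hermitian norms and set
$$f[l,w]=\|le\|^2+\|lw\|^2 .$$
Extend $f$ to $G/G'$ by $K$-invariance. The extension is smooth and proper. Its graph is the image of a semialgebraic set under the action map, so it is semialgebraic.

Scaling $w$ shows that a critical point $c=[l,w]$ has $w=0$. Then $le$ is critical for the squared norm on $Le$. By Kempf–Ness, the critical set of $f$, which is nonempty, is one $K$-orbit. Moreover $K_c$ is maximal compact in $lRl^{-1}$, which is a Levi subgroup of $G_c=lG'l^{-1}$. ∎

## 4. Radial flows on manifolds with corners

In this section $K$ is any compact Lie group, acting smoothly on a smooth semialgebraic manifold $\widehat M$. Let $r_1,\dots,r_n$ be invariant smooth semialgebraic functions on $\widehat M$. Assume that at each point the differentials of the $r_j$ vanishing there are linearly independent. Put
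$$M=\{\text{all }r_j\ge0\},\qquad M^\circ=\{\text{all }r_j>0\},\qquad\partial M=M\setminus M^\circ .$$

**Proposition 4.1.** *Suppose that $M$ is compact and $M^\circ$ has a radial function $f$ with core $C$. If $\partial M=\emptyset$, then $M=C$. Otherwise there are $\delta\in(0,1)$ and a smooth invariant vector field $\zeta$ on $M$, with flow $\varphi_t$ defined for all $t\ge0$, such that:*

1. *$\zeta r_j=1-r_j$ wherever $r_j\le\delta$;*
2. *$(b,t)\mapsto\varphi_t(b)$ is a bijection $\partial M\times[0,\infty)\to M\setminus C$;*
3. *$\varphi_t(b)$ approaches $C$ as $t\to\infty$, uniformly in $b$.*

*Consequently the flow identifies $K\backslash M$ with the cone over $K\backslash\partial M$, with vertex the orbit $C$, and $K_{\varphi_t(b)}=K_b$.*

*Proof.* If $\partial M=\emptyset$, then $f$ attains its maximum at a critical point. So $f$ is constant and $M=C$. Assume from now on that $\partial M\neq\emptyset$.

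*Step 1: compatibility near the boundary.* For a nonempty set $J$ of indices, let $Z_J$ be the set of $x\in M^\circ$ at which **no** tangent vector $v$ satisfies
$$df(v)<0,\qquad dr_j(v)>0\quad(j\in J).\tag{2}$$
This set is semialgebraic by Tarski–Seidenberg. We claim that its closure misses $\{r_j=0\text{ for all }j\in J\}$.

Otherwise the curve selection lemma [BCR, §2.5] gives a semialgebraic curve $\gamma(t)\in Z_J$ that tends to a point of that set as $t\downarrow0$. The functions $r_j(\gamma(t))$, $j\in J$, are positive and tend to $0$. By properness, $f(\gamma(t))\to\infty$. A semialgebraic function of one variable is differentiable, with derivative of constant sign, for small $t>0$. Hence $v=\gamma'(t)$ satisfies (2) for small $t$, a contradiction.

For $\varepsilon>0$ put $J(x)=\{j:r_j(x)\le\varepsilon\}$ and $M^\varepsilon=\{\text{all }r_j\ge\varepsilon\}$. By the claim and compactness, we can fix $\varepsilon<1$ so small that:

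- (2) is solvable for $J=J(x)$ whenever $x\in M^\circ$ and $J(x)\neq\emptyset$;
- the $dr_j$ with $j\in J(x)$ are independent at every $x\in M$;
- $J(x)=\emptyset$ on $C$.

*Step 2: the vector field.* Call a tangent vector $v$ at $x\in M$ *admissible* if:

- (a) $dr_j(v)>0$ whenever $r_j(x)\le\varepsilon$;
- (b) $dr_j(v)=1-r_j(x)$ whenever $r_j(x)\le\varepsilon/2$;
- (c) $df(v)<0$ if $x\in M^\varepsilon\setminus C$, and $v=0$ if $x\in C$.

These conditions are convex and $K$-invariant. We check that an admissible field exists near each $x$, noting that $J(y)\subset J(x)$ for $y$ near $x$.

If $J(x)=\emptyset$, take $-\operatorname{grad}f$ for any Riemannian metric. If $x\notin M^\varepsilon$, condition (c) is vacuous near $x$, and we solve the independent equations $dr_j(v)=1-r_j$ for $j\in J(x)$. If $x\in M^\varepsilon$ and $J(x)\ne\emptyset$, condition (b) is vacuous near $x$, and we extend a solution of (2) smoothly.

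A partition of unity, followed by averaging over $K$, gives an invariant admissible field $\zeta$. Assertion 1 holds with $\delta=\varepsilon/2$.

*Step 3: the flow.* By (a) and compactness, there is $\kappa>0$ with $\zeta r_j\ge\kappa$ on $\{r_j\le\varepsilon\}$ for every $j$. So the forward flow exists for all time and lies in $M^\circ$ for $t>0$. It lies in $M^\varepsilon$ for $t\ge\varepsilon/\kappa$.

The function $f$ is bounded on $M^\varepsilon$. For every $\eta>0$, the function $\zeta f$ has a negative upper bound on the compact set $M^\varepsilon\cap\{f\ge\min f+\eta\}$. Hence $f\circ\varphi_t\to\min f$ uniformly, which proves assertion 3.

A trajectory starting on $\partial M$ never returns to $\partial M$. It never meets $C$, where $\zeta$ vanishes. So the map in assertion 2 is well defined and injective.

For surjectivity, follow a point $x\notin C$ backwards. While it remains in $M^\varepsilon$, the value of $f$ increases at a rate bounded below, so it leaves $M^\varepsilon$. After that, some $r_j<\varepsilon$ decreases at rate at least $\kappa$. The trajectory therefore reaches $\partial M$ in finite time.

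Finally, assertions 2 and 3 give a continuous bijection from $(K\backslash\partial M)\times[0,\infty]$, with the end at $\infty$ collapsed to a point, onto $K\backslash M$. It is a homeomorphism because both spaces are compact Hausdorff. The equality of stabilizers holds because $\varphi_t$ is equivariant and injective. ∎

## 5. Proof of Theorem A

### 5.1. The real oriented blow-up

Write each $\mathcal O(D_i)$ as a ratio of $G$-linearized very ample line bundles. Invariant Fubini–Study metrics then give it a smooth, semialgebraic, $K$-invariant Hermitian metric. Define
$$\widehat M=\{(x,\nu_1,\dots,\nu_m):x\in X,\ \nu_i\in\mathcal O(D_i)_x,\ \|\nu_i\|=1,\ s_i(x)\in\mathbb R\nu_i\},$$
and define $r_i:\widehat M\to\mathbb R$ by $s_i(x)=r_i\nu_i$.

Near a point of $O_I$, take holomorphic coordinates in which $D_i=\{z_i=0\}$ for $i\in I$. Passing to $\widehat M$ locally replaces each such $z_i$ by polar coordinates $(\rho_i,\theta_i)\in\mathbb R\times S^1$, and $r_i$ is $\rho_i$ times a positive smooth function. So we are in the setting of §4, and $M=\{\text{all }r_i\ge0\}$ is compact. The projection $p:M\to X$ is surjective and $K$-equivariant. It identifies $M^\circ$ with $O$, and $r_i=\|s_i\|\circ p$ on $M$.

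Put $M_I=\{y\in M:r_i(y)=0\text{ for }i\in I\}$. It is nonempty exactly when $I\in\Sigma$. It is again a manifold with corners as in §4, for the functions $r_j$ with $j\notin I$. Its interior $M_I^\circ=p^{-1}(O_I)$ is the bundle of unit tori $(S^1)^I$ in $\mathcal N_I$.

**Lemma 5.1.** *For $I\in\Sigma$, the manifold $M_I^\circ$ has a radial function pulled back from $O_I$. The stabilizer in $K$ of a point of its core $C_I$ is a maximal compact subgroup of a conjugate of $H_{F(I)}$.*

*Proof.* Take the function $f$ on $O_I$ given by Lemma 3.1, with core $C$. The map $p:M_I^\circ\to O_I$ is a proper submersion. So $f\circ p$ is proper, and its critical set is $C_I=p^{-1}(C)$.

Let $c\in C$. The group $G_c$ acts on the fibre of $\mathcal N_I$ through a homomorphism $\psi:G_c\to(\mathbb C^*)^I$. By (T2), $\psi$ is surjective. By Lemma 2.1, its kernel is conjugate to $H_{F(I)}$.

The maximal compact subgroup $K_c$ is Zariski dense in a Levi subgroup of $G_c$. Hence $\psi(K_c)$ is a compact Zariski dense subgroup of $(\mathbb C^*)^I$, so it equals $(S^1)^I$. Therefore $C_I$ is one $K$-orbit, with stabilizer $K_c\cap\ker\psi$.

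A maximal compact subgroup of $\ker\psi$ can be conjugated into $K_c$ by an element of $G_c$. Since $\ker\psi$ is normal, this conjugate is again maximal compact in $\ker\psi$. It must therefore equal $K_c\cap\ker\psi$. ∎

### 5.2. The induction

Put $\square_I=\{\tau\in\square:\tau_i=0\text{ for }i\in I\}$ and $\partial\square_I=\bigcup_{J\supsetneq I}\square_J$. For $I\in\Sigma$, let $a_I\in\square_I$ have coordinates $0$ on $I$ and $1$ elsewhere. Every $\tau\in\square_I$ other than $a_I$ is uniquely of the form
$$\tau=a_I+e^{-t}(\beta-a_I),\qquad\beta\in\partial\square_I,\quad t\ge0,$$
namely with $e^{-t}=\max_{j\notin I}(1-\tau_j)$. Moreover $S(\tau)=S(\beta)$. Thus $\square_I$ is the cone over $\partial\square_I$ with vertex $a_I$.

By descending induction on $|I|$, we construct compatible continuous invariant maps $\tau:M_I\to\square_I$ such that:

- (i) $\tau$ induces a homeomorphism $K\backslash M_I\to\square_I$;
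- (ii) for $y\in M_I$, the group $K_y$ is the stabilizer of a point of $C_{S(\tau(y))}$;
- (iii) for some $\delta>0$ and every $j$, we have $\tau_j=r_j$ on $M_I\cap\{r_j\le\delta\}$.

If $I$ is maximal in $\Sigma$, then $M_I=C_I$ by Proposition 4.1, and $\square_I=\{a_I\}$. The constant map works.

Otherwise $\tau$ is already defined and continuous on $\partial M_I=\bigcup_{J\supsetneq I}M_J$. By (i) for all $J\supsetneq I$, it maps each $K\backslash M_J^\circ$ bijectively onto $\square_J\setminus\partial\square_J$. Hence it induces a continuous bijection $K\backslash\partial M_I\to\partial\square_I$, which is a homeomorphism by compactness.

Apply Proposition 4.1 to $M_I$, using Lemma 5.1, and define
$$\tau(\varphi_t(b))=a_I+e^{-t}(\tau(b)-a_I)\quad(b\in\partial M_I),\qquad\tau(C_I)=a_I .$$
This is the cone of a homeomorphism, so (i) holds. Both the stabilizer and $S(\tau)$ are constant along trajectories, and $S(a_I)=I$. So (ii) holds.

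For (iii), take $\delta$ small enough for Proposition 4.1 and for the previous steps. If $j\in I$, both $\tau_j$ and $r_j$ vanish. Let $j\notin I$. Shrink $\delta$ so that $r_j>\delta$ on $C_I$, and suppose $r_j(\varphi_t(b))\le\delta$. The set $\{r_j>\delta\}$ is forward invariant, so $r_j\le\delta$ along the whole segment from $b$ to $\varphi_t(b)$. On this segment $r_j$ and $\tau_j$ both solve $\dot y=1-y$, and they agree at $b$. Hence they are equal. This completes the induction.

### 5.3. Conclusion

Take $I=\emptyset$. By (i), $\tau_j$ and $r_j$ have the same zero set. So $\tau$ induces a homeomorphism $K\backslash O\to\square\cap(0,1]^m$. Define
$$\operatorname{Log}x=-\sum_j(\log\tau_j(x))\,e_j .$$
Part (1) follows because the map (1) is a homeomorphism.

If $\operatorname{Log}x\in F^\circ$, then $F=F(S(\tau(x)))$. So part (2) follows from (ii) and Lemma 5.1.

By (iii), $\tau_j/r_j$ extends to a positive continuous function on the compact space $M$. Any two continuous metrics on a line bundle over $X$ have bounded ratio. This proves part (3).

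For part (4), it suffices to show that each fibre of $p$ lies in one $K$-orbit, since then $K\backslash M=K\backslash X$. The fibres over $O_I$ are orbits of the torus $\mathbb T=(S^1)^I$, which acts on $M_I$ by rotating the $\nu_i$ with $i\in I$. This action commutes with $K$. It preserves every $r_j$ and the radial functions of Lemma 5.1 for all $J\supset I$.

Apply Proposition 4.1 with the group $K\times\mathbb T$, and repeat §5.2 on $M_I$ with the resulting vector fields. We obtain a $\mathbb T$-invariant map $M_I\to\square_I$ whose fibres are single $K$-orbits. Hence $\mathbb T$ preserves every $K$-orbit, as required. ∎

## 6. Proof of Theorem B

A Puiseux point $\gamma$ of $O$ has a limit $\gamma(0)\in X$. Since $\mathcal D$ contains no orbit, a general translate of $\mathcal D$ misses $\gamma(0)$. So (T3) gives
$$\operatorname{trop}\gamma=\sum_i\operatorname{ord}_u(\gamma^*s_i)\,e_i .\tag{3}$$

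**Part (1).** Let $\mathcal Y'$ be a resolution of the closure of $\mathcal Y$ in $X\times\mathbb C$ on which the zero set of $u\prod s_i$ has normal crossings. The map $u:\mathcal Y'\to\mathbb C$ is proper and surjective.

Cover its fibre over $0$ by the interiors of finitely many closed unit coordinate polydiscs $\mathbb D$, centred on that fibre, on which
$$u=c\prod_{k=1}^q z_k^{b_k},\qquad\|s_i\|\asymp\prod_{k=1}^q|z_k|^{a_{ik}}.$$
Here $z_1,\dots,z_q$ are the coordinates that actually occur in these monomials. The factor $c\neq0$ is constant, because a unit can be absorbed into a coordinate with $b_k>0$. By properness, these polydiscs cover all fibres over small $u$.

Put $w_k=\sum_ia_{ik}e_i$ and
$$P_{\mathbb D}=\Big\{\sum_k y_kw_k:\ y_k\ge0,\ \sum_kb_ky_k=1\Big\}.$$

We claim that $\operatorname{Trop}\mathcal Y=\bigcup P_{\mathbb D}$. A Puiseux point of the generic fibre lifts to $\mathcal Y'$, and the lift has its limit in the interior of some $\mathbb D$. Taking $y_k=\operatorname{ord}_uz_k$ in (3) shows that its tropicalization lies in $P_{\mathbb D}$. Conversely, every positive rational solution of $\sum b_ky_k=1$ is realized by an arc $z_k=c_ku^{y_k}$ with $c\prod c_k^{b_k}=1$. Such solutions are dense among all nonnegative solutions, and each $P_{\mathbb D}$ is closed. This proves the claim.

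By Theorem A(3), on the part of $\mathbb D$ lying over $\mathcal Y$ we have
$$\operatorname{Log}=\sum_k(-\log|z_k|)\,w_k+O(1).$$
On the fibre over $u$, the numbers $y_k=-\log|z_k|$ range over all nonnegative solutions of $\sum b_ky_k=\log|c|-\log|u|$. So the image of this part of the fibre is at uniformly bounded Hausdorff distance from $(\log|c|-\log|u|)P_{\mathbb D}$.

The polyhedron $P_{\mathbb D}$ is the sum of a polytope and a cone. Hence the last set is at uniformly bounded distance from $(-\log|u|)P_{\mathbb D}$. Taking the union over $\mathbb D$ and dividing by $-\log|u|$ proves the estimate.

For a fixed $Y$, apply this to the components of $Y\times\mathbb C^*$, and use that $\operatorname{Trop}Y$ is invariant under positive scaling.

**Part (2).** Let $V_\lambda\subset\mathbb C[O]$ be the simple submodule with highest weight vector $f_\lambda$. Its spherical function is, up to a positive constant, $\phi_\lambda=\sum_l|h_l|^2$, where $(h_l)$ is an orthonormal basis for a $K$-invariant inner product. For a finite set $\Gamma$ of such weights,
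$$\operatorname{sLog}_{\Gamma,t}=(\log_t\phi_\lambda)_{\lambda\in\Gamma}.$$
The cone $\mathcal V$ is mapped to $\mathbb R^\Gamma$ by $\iota(v)=(\langle\lambda,v\rangle)_{\lambda\in\Gamma}$.

By (T3), $(gf_\lambda)\prod_is_i^{-\langle\lambda,e_i\rangle}$ is a regular section of $\mathcal O(-\sum\langle\lambda,e_i\rangle D_i)$ that vanishes only on $g\mathcal D$. The $gf_\lambda$ span $V_\lambda$, and $\bigcap_g g\mathcal D=\emptyset$. Hence $\phi_\lambda\prod_i\|s_i\|^{-2\langle\lambda,e_i\rangle}$ extends to a positive continuous function on $X$.

Theorem A(3) now gives $\log\phi_\lambda=-2\langle\lambda,\operatorname{Log}\rangle+O(1)$. For $0<t<1$ this says
$$\operatorname{sLog}_{\Gamma,t}=\frac{2\,\iota\circ\operatorname{Log}+O(1)}{|\log t|}$$
uniformly on $O$. The assertion follows from part (1) and the scaling invariance of $\operatorname{Trop}Y$. ∎

## 7. Proof of Theorem C

### Existence

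Choose $n\geq1$ such that $\mathcal O(n\mathcal D)$ is $G$-linearizable. Fix a linearization and a $K$-invariant Hermitian metric. The canonical section $s$ is a $B$-eigenvector, of some weight $\lambda$. We will maximize $\|s\|$ on each $K$-orbit.

Regard $\lambda$ as an element of $\mathfrak g^*$ vanishing on the root spaces of $T$. Its real part then vanishes on $\mathfrak k$. Its coadjoint stabilizer $L$ is a Levi subgroup, and $L$ preserves the highest weight line $\mathbb Cs$. Define
$$\Phi:X\setminus\mathcal D\to\mathfrak g^*,\qquad\Phi(x)(\xi)=\frac{(\xi s)(x)}{s(x)} .$$
This map is equivariant for $B$ and for $L$, and $\Phi(x)$ agrees with $\lambda$ on $\mathfrak b$. Put $Z=O\cap\Phi^{-1}(\lambda)$.

*Step 1: maximizers lie in $Z$ and in a fixed compact set.* Since $K$ is Zariski dense in $G$, no $K$-orbit lies in $\mathcal D$. Hence
$$c=\min_{x\in X}\max_{k\in K}\|s(kx)\|>0 .$$
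Let $x\in O$ maximize $\|s\|$ on its $K$-orbit. Then $x$ lies in the compact set $\Omega=\{\|s\|\ge c\}\subset X\setminus\mathcal D$.

Differentiating $\log\|s\|$ along the orbit shows that $\operatorname{Re}\Phi(x)$ vanishes on $\mathfrak k$. So the real part of the complex linear form $\Phi(x)-\lambda$ vanishes on $\mathfrak k+\mathfrak b=\mathfrak g$. Therefore $x\in Z$.

*Step 2: $Z$ is a $T$-orbit.* The set $Z$ is $L$-stable. It is closed in the affine open $B$-orbit, so it is affine. Any two points of $Z$ differ by an element of $B$, and this element must fix $\lambda$. Thus the Borel subgroup $B\cap L$ of $L$ is transitive on $Z$.

Every highest weight vector of $L$ in $\mathbb C[Z]$ is therefore nowhere zero. By Rosenlicht's theorem, a nowhere zero regular function on a connected algebraic group is a multiple of a character. So these vectors are $L$-eigenvectors, and $[L,L]$ acts trivially on $Z$.

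Hence $Z=Tz$ for any $z\in Z$. The stabilizer $B_z$ lies in $L$, so it is the product of $T_z$ and the unipotent radical of $B\cap L$. The lattice $\Lambda$ consists of the characters of $B$ trivial on $B_z$. It is therefore the character lattice of $T/T_z$, and $Z=(T\cap K)\exp(N_{\mathbb R})z$.

*Step 3: the cone.* The function $\|s\|$ is invariant under $T\cap K$. By Steps 1 and 2, every $K$-orbit in $O$ therefore contains a point $\exp(v)z\in\Omega$.

For a spherical root $\sigma$, (T3) shows that $f_{-\sigma}$ is regular on $X\setminus\mathcal D$, hence bounded on $\Omega$. Since
$$|f_{-\sigma}(\exp(v)z)|=e^{\langle\sigma,v\rangle}|f_{-\sigma}(z)|,$$
we get $\langle\sigma,v\rangle\le c'$ for all $\sigma$, with $c'$ independent of the orbit. Choose $v_0$ with $\langle\sigma,v_0\rangle=c'$ for all $\sigma$. Then $v\in v_0+\mathcal V$, so $x_0=\exp(v_0)z$ has the required property.

### Failure of uniqueness

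Let $G=\mathrm{SL}_2^3$ and let $H$ be the diagonal subgroup. The spherical roots are the three simple roots, so $\mathcal V$ is the antidominant chamber $[0,\infty)^3$.

For any $K$, the space $K\backslash G/H$ is the space of congruence classes of ordered triples of points in hyperbolic $3$-space. Side lengths identify it with the cone in $\mathbb R^3$ defined by the triangle inequalities. Its boundary consists of the collinear triples.

For any maximal torus of $B$ and any $x_0$, the class of $\exp(v)x_0$ is a triple $(\gamma_1(v_1),\gamma_2(v_2),\gamma_3(v_3))$. Each $\gamma_i$ is an orbit of a one-parameter group of hyperbolic translations. It stays at constant distance from a geodesic and tends to a point $\xi_i$ at infinity. The point $x_0$ lies in the open $B$-orbit exactly when $\xi_1,\xi_2,\xi_3$ are distinct. In that case, after normalizing speeds, the side lengths are $v_i+v_j+O(1)$. So $v\mapsto K\exp(v)x_0$ is proper.

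If this map were bijective, it would be a homeomorphism of manifolds with boundary, and would preserve boundaries. Then $\gamma_1(0),\gamma_2(v_2),\gamma_3(v_3)$ would be collinear for all $v_2,v_3\ge0$.

For large $v_2$, the line through $\gamma_1(0)$ and $\gamma_2(v_2)$ would contain the whole nonconstant curve $\gamma_3$. This line would thus be independent of $v_2$, with endpoints $\xi_2$ and $\xi_3$. By symmetry, $\gamma_3$ would also lie on the line with endpoints $\xi_1$ and $\xi_3$. This is impossible since $\xi_1\ne\xi_2$. ∎

**Remark.** In this example, the slice representation at a triple of coincident points is $\mathbb R^3\oplus\mathbb R^3$, with $\mathrm{SU}(2)$ acting by rotations. Its quotient is the round cone of positive semidefinite $2\times2$ Gram matrices. Thus $K\backslash G/H$, with its quotient smooth structure, need not be a smooth manifold with corners. "Homeomorphism" in Theorem A cannot be replaced by "diffeomorphism".
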